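\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{On the breakup of generic bubbles in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

When gas is withdrawn from a bubble surrounded by an incompressible liquid, in a Hele-Shaw cell or in a porous medium, the bubble contracts and may fall into pieces. Entov and Etingof \cite{EE1,EE2} developed the planar theory of this process. They describe it as a sequence of classical solutions separated by topological transformations, and state without proof that there are finitely many transformations (\cite{EE2}, Remark 2.1). Their motivation, gas recovery, also calls for a theory in space, where conformal maps are not available. In this paper we justify their picture for a generic bubble in $\R^n$, for every $n\ge3$. Namely, \emph{for an open and dense set of initial bubbles, the whole flow has only finitely many singular points in space-time, and all of them are nondegenerate.} In $\R^3$ they are of three kinds: a convex piece disappears, a neck pinches off, or two smooth sheets touch at one point and a hole opens.

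At each time the flow solves an obstacle problem. Schaeffer \cite{Sc} conjectured that a single generic solution of that problem has no singular points. A flow always has some, since the bubble must disappear, so the question for flows is how many there are and of what kind. Figalli, Ros-Oton and Serra \cite{FRS} proved that the singular times have measure zero for $n\le4$, following Monneau's work \cite{M} in the plane, and Kim \cite{K} reached $n=5$. Franceschini and Zato\'n \cite{FZ} showed that they are countable for $n=2$. Collins, Kim and Munoz \cite{CKM} found closing rates and limit shapes at singular points other than collisions, for the flow with a source. These results apply to every flow, but already for $n=3$ they allow uncountably many singular times and infinitely many pieces. An analog of our theorem for mean curvature flow was recently obtained by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}.

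Our main tool is an inequality for potentials of nearly flat charges (Theorem \ref{flat}). It shows that a certain $2n$-dimensional space of perturbations is always felt at a collision point, whatever the pattern of holes in the surrounding film of gas. This is exactly the number of perturbations needed to apply Sard's theorem for Lipschitz maps. We do not decide whether \emph{every} bubble has finitely many singular times.

The paper is organized in the following way. Section 2 contains the model, the known facts we use, and the main theorem. In Sections 3 and 4 we show that nondegenerate singular points are isolated and that nondegeneracy is an open condition. In Section 5 we prove the inequality, and in Section 6 we construct the perturbations. In Section 7 we use them to remove the degenerate points. In Section 8 we describe the topological transformations that remain.

\section{The model and the main theorem}

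\subsection{The model}
Throughout, $n\ge3$, $D_r$ is the ball of radius $r$ about the origin, and $\|w\|_r$ is the mean of $|w|$ over $D_r$. We write $N\sigma$ for the Newtonian potential of $\sigma$, so that $-\Delta N\sigma=\sigma$.

A \emph{bubble} is a bounded open set $B\subset\R^n$ with smooth boundary and connected exterior. With the $C^\infty$ topology on boundaries, bubbles form a second countable Baire space $\mathcal B$. Let $K(t)$ be the gas region at time $t$, with $K(0)=\overline B$. The pressure $\Phi$ is harmonic outside $K(t)$, vanishes on $K(t)$ and tends to $1$ at infinity. The boundary moves into the gas with speed $|\nabla\Phi|$. Prescribing the rate of suction instead, as in \cite{EE2}, only changes the time variable.

The function $u_t=\int_0^t\Phi\,dt'$ satisfies
\begin{equation}\label{weak}
u_t\ge0,\qquad \Delta u_t=\chi_B\,\chi_{\{u_t>0\}},\qquad u_t(\infty)=t.
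\end{equation}
This problem has a unique solution for each $t>0$, and the weak solution of the contraction problem is defined by $K(t)=\{u_t=0\}$. In terms of the gravity potential $\Pi_B=-N\chi_B$,
\begin{equation}\label{pot}
u_t=t+\Pi_B+N\chi_{K(t)}.
\end{equation}

The maximum principle and Hopf's lemma give the following. The function $u_t$ depends continuously on $(B,t)$, and $0\le u_{t'}-u_t\le t'-t$ for $t'>t$. The set $K(t)$ is a compact subset of $B$ with connected complement, and it is empty for $t>-\min\Pi_B$. Also $u_{t'}>u_t$ outside $K(t)$, so comparison of $u_{t'}$ with small translates of $u_t$ shows that $K(t')$ lies in the interior of $K(t)$.

\subsection{Regular and singular points}
Inside $B$, the function $u=u_t$ solves the obstacle problem $u\ge0$, $\Delta u=\chi_{\{u>0\}}$. We recall five facts about its solutions. For the first three see \cite{C,M,PSU}.

\smallskip
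(O1) Bounded solutions are locally bounded in $C^{1,1}$. If $u(x)>0$, then $u\ge r^2/2n$ somewhere within distance $r$ of $x$. Hence a compact subset of the interior of $\{u=0\}$ stays in the zero set under small perturbations. If $w$ is a difference of two solutions, then $w\Delta w\ge0$, so $|w|$ is subharmonic. The functions $|\partial_eu|$ are also subharmonic.

\smallskip
(O2) At a point $x_0\in\partial\{u>0\}$, the limit of $r^{-2}u(x_0+rx)$ as $r\to0$ exists. Either it is $\frac12(x\cdot\nu)_+^2$, and $x_0$ is \emph{regular}, or it is a quadratic form $p\ge0$ with $\Delta p=1$, and $x_0$ is \emph{singular}. Near a regular point the boundary is smooth and $u$ is smooth up to it. The same holds, with uniform bounds, for all solutions close to $u$, and their boundaries are $C^\infty$-close to that of $u$.

At a singular point we put $V=\{p=0\}$ and $m=\dim V$. We call $x_0$ a \emph{collapse point} if $m\le n-2$, and a \emph{collision point} if $m=n-1$.

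\smallskip
(O3) (Monneau's formula.) If $x_0$ is singular and $p'\ge0$ is any quadratic form with $\Delta p'=1$, then the mean of $r^{-4}(u(x_0+\cdot)-p')^2$ over $\partial D_r$ is nondecreasing in $r$. Let $u_j\to u$, and let $x_j\to x_0$ be singular points of $u_j$. Then $x_0$ is singular and the forms $p_j$ tend to $p$. Moreover, for each $\eta>0$ there is a ball about $0$ in which the zero set of $u_j(x_j+\cdot)$ lies in the cone $\{\dist(x,V)\le\eta|x|\}$ for all large $j$.

\smallskip
(O4) Let $0$ be a collision point with $p=\frac12x_n^2$, and write $x=(y,x_n)$. Then $|u-p|\le C|x|^3$, where $C$ depends only on $n$, $\sup u$ and the distance to the boundary of the domain. Moreover $u=p+q+o(|x|^3)$, where
\begin{equation}\label{cubic}
q=-x_na(y)-|x_n|b(y)+\tfrac16\left(x_n^3\Delta a+|x_n|^3\Delta b\right)
\end{equation}
for some quadratic forms $a$ and $b\ge0$. Indeed, by \cite{FS} the frequency of $u-p$ is monotone, and its limit is the degree, greater than $2$, of a homogeneous solution of the thin obstacle problem. By \cite{FrS} this degree is at least $3$. The existence and the form of $q$ are proved in \cite{FRS}, Sections 4 and 5.

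\smallskip
(O5) (\cite{FS}, Proposition 2.10.) Let $0$ be a collapse point with $m=1$. Then either $u-p=O(|x|^3)$, or along a sequence $r\to0$ positive multiples of $(u-p)(rx)$ converge in $L^2(D_1)$ to a harmonic quadratic form which is negative on $V\setminus\{0\}$.

\smallskip
By (O1) and the strict monotonicity of $K(t)$, each $x\in B$ lies on $\partial K(t)$ for exactly one time $t=T(x)$, and $T$ is continuous. A \emph{singular point of the flow} is a pair $(x,t)$, $t>0$, such that $x$ is a singular point of $u_t$.

\subsection{The main theorem}
\begin{definition}
A collapse point $x_0$ is \emph{degenerate} if $\|\partial_eu(x_0+\cdot)\|_r=O(r^{3/2})$ as $r\to0$ for some unit vector $e$. A collision point is \emph{degenerate} if the form $b$ in \eqref{cubic} is not positive definite.
\end{definition}

For a smooth function the first condition says that the Hessian is degenerate. At a neck, however, $u$ is not smooth, and a point with $m>0$ can be nondegenerate.

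\begin{theorem}\label{main}
Let $n\ge3$. The bubbles whose flow has no degenerate singular points form an open and dense set $\mathcal G\subset\mathcal B$. For $B\in\mathcal G$ the following statements hold.

(i) The flow has finitely many singular points. Between the singular times, $\partial K(t)$ is a smooth hypersurface moving by isotopy. The number of components of $K(t)$ never exceeds the number of singular points.

(ii) Components disappear exactly at the singular points with $m=0$, and they are convex shortly before they do.

(iii) At a singular point $(x_0,t_0)$ with $m=1$, a neck pinches off. Namely, in a small cylinder with axis $x_0+V$ and for $t$ near $t_0$, the sections of $K(t)$ orthogonal to the axis are convex. For $t\le t_0$ they are all nonempty. For $t>t_0$ they are empty exactly along one interval of the axis, which shrinks to $x_0$ as $t\to t_0$.

(iv) At a singular point $(x_0,t_0)$ with $m=n-1$, two smooth sheets of the boundary touch with nondegenerate quadratic contact, and a hole opens. The part of $K(t)$ in a small closed ball about $x_0$ stays connected.
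\end{theorem}

For $n=3$ the list (ii)--(iv) is complete. For $n\ge4$ there may also be points with $2\le m\le n-2$. They are covered by (i), but we give no normal form for them.

\subsection{Small times}
\begin{lemma}\label{short}
For each $B\in\mathcal B$ there is $t_1>0$ such that no bubble close to $B$ has a singular point with $t<t_1$.
\end{lemma}

\begin{proof}
Let $B_j\to B$ have singular points $(x_j,t_j)$ with $t_j\to0$, and let $u_j$ be the solutions at these times. Let $d$ be the signed distance to $\partial B_j$, positive outside. Comparison with the radial solutions for interior balls gives $u_j\le Ct_j(t_j+d_+)$, and $u_j=0$ where $d\le-Ct_j$. Hopf's lemma gives $u_j\ge ct_jd$ near $\partial B_j$.

Place the origin at the point of $\partial B_j$ nearest to $x_j$, with outer normal $e_n$. A subsequence of $t_j^{-2}u_j(t_jx)$ converges to a function $U$ with
$$\Delta U=\chi_{\{x_n<0\}}\chi_{\{U>0\}},\qquad c(x_n)_+\le U\le C(1+(x_n)_+),$$
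and $U=0$ for $x_n\le -C$. In particular $\nabla U$ is bounded. For horizontal $e$, the function $|U(\cdot+e)-U|$ is bounded, subharmonic and zero on a half-space, so it vanishes. Hence $U=\frac12(x_n+h)_+^2$ for $x_n\le0$, with $h\ge c$. All its free boundary points are regular, which contradicts (O3).
\end{proof}

\section{Collapse points}

We start with a three-ball estimate, of a type familiar from the work of Simon \cite{Si}.

\begin{lemma}\label{three}
There are $\eta_1,C>0$, depending only on $n$, with the following property. Let $V$ be a subspace of dimension at most $n-2$, and $0<r\le s\le R$. Suppose that $|w|$ is subharmonic in $D_R$, and that $w$ is harmonic where $\dist(x,V)>\eta_1\max(|x|,r)$. Then
$$\|w\|_s\le C(s/R)^{3/2}\|w\|_R+C(s/r)^{5/4}\|w\|_r.$$
\end{lemma}

\begin{proof}
Let $h$ be harmonic with $\|h\|_1\le1$ and $\|h\|_\vartheta\ge\vartheta^{3/2}$. We have $h=l+O(|x|^2)$ with $l$ affine, and $\|l\|_{\vartheta^2}\ge c\vartheta\|l\|_\vartheta$. So $\|h\|_{\vartheta^2}\ge2\vartheta^{5/4}\|h\|_\vartheta$ if $\vartheta=\vartheta(n)$ is small.

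Put $a_j=\|w\|_{\vartheta^jR}$. If $\eta_1$ is small and $\vartheta^jR\ge r$, then $a_{j+1}\ge\vartheta^{3/2}a_j$ implies $a_{j+2}\ge\vartheta^{5/4}a_{j+1}$. Indeed, normalized counterexamples with $\eta_1\to0$ would be locally bounded. They would subconverge in $L^1_{\rm loc}$ to a harmonic function, since $V$ is removable, and this contradicts the previous paragraph.

Let $J$ be the first index with $\vartheta^JR\le r$. It follows that for each $j\le J$ either $a_j\le\vartheta^{3j/2}a_0$ or $a_j\le\vartheta^{-5(J-j)/4}a_J$. Since $\|w\|_s$ is nondecreasing in $s$, this proves the lemma.
\end{proof}

If the hypothesis holds for all $r$, and $\|w\|_r=O(r^{3/2})$, then letting $r\to0$ gives the uniform bound
\begin{equation}\label{uniform}
\|w\|_s\le C(s/R)^{3/2}\|w\|_R.
\end{equation}

\begin{theorem}\label{iso1}
Let $(0,t_0)$ be a nondegenerate collapse point for $B$. Then it has a neighborhood in which every bubble close to $B$ has at most one singular point, and that point is nondegenerate.
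\end{theorem}

\begin{proof}
Let $u=u_{t_0}$. Let $B_j\to B$ have solutions $u^j_t$ and singular points $(x_j,t_j)\to(0,t_0)$. By (O3) these are collapse points, and Lemma \ref{three} applies in a ball of fixed radius about $x_j$. If they are degenerate in directions $e_j$, then \eqref{uniform} gives $\|\partial_{e_j}u^j_{t_j}(x_j+\cdot)\|_r\le Cr^{3/2}$ with $C$ independent of $j$. Then the origin is degenerate, a contradiction.

Suppose that $B_j$ has a second singular point $(x_j',t_j')\to(0,t_0)$, with $t_j'\ge t_j$. Put $\eps_j=|x_j'-x_j|+t_j'-t_j$. We may assume that $(x_j'-x_j,t_j'-t_j)/\eps_j\to(e,\tau)\ne0$. The functions
$$w_j=\eps_j^{-1}\big(u^j_{t_j'}(x_j'+\cdot)-u^j_{t_j}(x_j+\cdot)\big)$$
are uniformly bounded, and each is $O(|x|^2)$. So $\|w_j\|_r\le Cr^{3/2}$ by \eqref{uniform}.

If $\tau=0$, then $w_j\to\partial_eu$ uniformly, and the origin is degenerate. Let $\tau>0$. The quotients $(u^j_{t_j'}-u^j_{t_j})/(t_j'-t_j)$ lie in $[0,1]$, are harmonic where $u^j_{t_j}>0$, and tend to $1$ at infinity. So, outside $K(t_0)$, a subsequence of $w_j$ tends to $\partial_eu+\tau\Phi$ with $\Phi$ positive and harmonic. A subspace of codimension two has zero capacity. Hence the complement of a thin cone around it carries a positive harmonic function with zero boundary values, homogeneous of degree less than $1/2$. By comparison, $\Phi\ge cr^{1/2}$ on a fixed portion of $D_r$. As $\partial_eu=O(|x|)$, this contradicts the bound on $w_j$.
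\end{proof}

\section{Collision points}

In this section $(0,t_0)$ is a nondegenerate collision point, $u=u_{t_0}$, and $a,b,q$ are as in \eqref{cubic}. Put $z=x_n-a(y)$.

\subsection{The two sheets}
The barrier in the next proof is of the kind used in \cite{FRS}.

\begin{lemma}\label{sheets}
Near the origin $u=u^++u^-$, where $u^\pm$ solve the obstacle problem and $\{u^\pm>0\}=\{\pm(x_n-\gamma^\pm(y))>0\}$. The functions $\gamma^\pm$ are smooth, and $\gamma^\pm=a\pm b+O(|y|^3)$.
\end{lemma}

\begin{proof}
Let $P=\frac12z^2+\frac16z^3\Delta a$. Then $\Delta P=1+O(|x|^2)$, and
$$u=P-|z|b(y)+\tfrac16|z|^3\Delta b+o(|x|^3).$$
Take a point $x^0=(y^0,a(y^0))$ with $|y^0|=r$ small. Since $b>0$, there is $c>0$ such that $u\le P-cr^2|z|+o(r^3)$ for $|x-x^0|\le cr$. Fix a small $\kappa>0$ and consider
$$P+\kappa r\left(|y-y^0|^2-2nz^2\right).$$
For small $r$ this function is nonnegative in that ball, has Laplacian less than $1$, and exceeds $u$ on the boundary sphere. By comparison $u(x^0)=0$.

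So $u$ vanishes on $\{z=0\}$, and $u^\pm=u\chi_{\{\pm z>0\}}$ are solutions for which the origin is regular. Now (O2) gives the graphs $\gamma^\pm$, and comparing the Taylor expansions of $u^\pm$ with \eqref{cubic} gives their quadratic parts.
\end{proof}

\subsection{Opening of the hole}
After the sheets meet, the flow is governed at small scales by the thin obstacle problem. Its solutions are the superharmonic functions $W\in H^1_{\rm loc}$ which are harmonic off $\{x_n=0\}$, nonnegative on this plane, and satisfy $W\Delta W=0$. We use three standard facts \cite{GP,PSU}. The even part in $x_n$ of a solution is a solution. For two solutions, $(W-W')_+$ is subharmonic. Finally, if an even solution satisfies $\|W(x_*+\cdot)\|_s=O(s^2)$ at a point $x_*$ of the plane, then $s^{-2}W(x_*+sx)$ subconverges as $s\to0$ to a quadratic form, possibly zero.

\begin{theorem}\label{iso2}
The conclusion of Theorem \ref{iso1} holds for nondegenerate collision points.
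\end{theorem}

\begin{proof}
\emph{Step 1: independent sheets.} Fix $r$ so small that for $|y|\le r$ the function $\gamma^+-\gamma^-$ is uniformly convex, and $\gamma^-<a<\gamma^+$ if $y\ne0$. Let $v$ be a solution close to $u$. By (O1) it vanishes near $\{z=0\}\cap\partial D_r$. Let $v^\pm$ solve the obstacle problem in $D_r$ with boundary values $v\chi_{\{\pm z>0\}}$. Then $v^\pm$ is close to $u^\pm$. It vanishes on $\{\pm z\le0\}\setminus D_{r/4}$, because the lower bound in (O1) remains valid near a part of the sphere with zero data. In $D_{r/2}$, the free boundary of $v^\pm$ is a graph $\gamma_v^\pm$ which is $C^\infty$-close to $\gamma^\pm$. So the gap $\gamma_v=\gamma_v^+-\gamma_v^-$ is uniformly convex, with its minimum near $0$.

If $\min\gamma_v\ge0$, then $v=v^++v^-$ by uniqueness. In this case $v$ has a singular point near $0$ only if $\min\gamma_v=0$, and it is a single nondegenerate collision. For a given bubble this happens at no more than one time. Indeed, the sheets move monotonically toward each other, so two such collisions would occur at the same point $x$, which lies on the boundary only at the time $T(x)$.

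It remains to exclude singular points near $0$ when $\min\gamma_v<0$. Suppose that such solutions $v_j\to u$ have singular points $x_j\to0$.

\emph{Step 2: the limit problem.} At the minimum of the gap the two graphs have parallel tangent planes. Move the origin to the midpoint between them, and turn the axes so that these planes are horizontal. Then, as $j\to\infty$ and $y\to0$,
$$\gamma^\pm_{v_j}=\mp\delta_j+a\pm b+o(\delta_j+|y|^2),\qquad 0<\delta_j\to0.$$
The overlap $O_j=\{v_j^+>0,\ v_j^->0\}$ lies in $\{|y|\le C\delta_j^{1/2},\ |x_n|\le C\delta_j\}$. The sum $v_j^++v_j^-$ is a subsolution, and adding $N\chi_{O_j}$ makes it a supersolution. Thus
$$0\le v_j-v_j^+-v_j^-\le N\chi_{O_j}\le C\delta_j^{3/2}.$$
Put $\rho_j=\delta_j^{1/2}+|x_j|$. We may assume that $\delta_j/\rho_j^2\to\delta$ and $x_j/\rho_j\to x_*$, where $\delta^{1/2}+|x_*|=1$. By Taylor's formula for $v_j^\pm$,
$$v_j^++v_j^-=\tfrac12x_n^2+q+\delta_j|x_n|+o(\rho_j^3)\quad\text{for }|x|=O(\rho_j).$$
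So the functions $w_j(x)=\rho_j^{-3}(v_j-\frac12x_n^2)(\rho_jx)$ are locally bounded. They satisfy $\Delta w_j\le0$ and $w_j\Delta w_j\ge0$, so a subsequence converges weakly in $H^1_{\rm loc}$ to some $W$, and
\begin{equation}\label{hertz}
0\le W-q-\delta|x_n|\le C\delta^{3/2}.
\end{equation}
The limit is superharmonic, harmonic off the plane, and nonnegative on it. Also $W\Delta W\ge0$, by lower semicontinuity of the Dirichlet integral. Hence $W$ solves the thin obstacle problem. Let $W_e$ and $q_e$ be the even parts of $W$ and $q$.

Let $d_j$ be the last coordinate of $x_j$. Since $v_j(x_j)=0$, we have $d_j^2\le C\rho_j^3$, so $x_*$ lies in the plane. Apply Monneau's formula to
$$v_j(x_j+\rho_jx)-\tfrac12\rho_j^2x_n^2=\rho_j^3w_j(x_j/\rho_j+x)+\rho_jd_jx_n+\tfrac12d_j^2.$$
If $d_j/\rho_j^2$ were unbounded, division by $\rho_jd_j$ would give $\|x_n\|_s=O(s^2)$, which is false. So we may divide by $\rho_j^3$, pass to the limit and take even parts. We obtain
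\begin{equation}\label{order2}
\|W_e(x_*+\cdot)\|_s=O(s^2).
\end{equation}

\emph{Step 3: a contradiction.} If $\delta=0$, then $W_e=q_e$ and $|x_*|=1$, so \eqref{order2} contradicts $b>0$. Let $\delta>0$. For $\mu>1$ consider the solution $W^\mu=\mu^3W_e(\cdot/\mu)$. By \eqref{hertz}, the function $W^\mu-W_e-(\mu^2-1)\delta|x_n|$ is bounded. Therefore $(W_e-W^\mu)_+$ is a bounded subharmonic function supported in a slab, and it vanishes. The maximum principle in each half-space now gives $W^\mu-W_e\ge(\mu^2-1)\delta|x_n|$. Differentiating at $\mu=1$, we get
$$3W_e-x\cdot\nabla W_e\ge2\delta|x_n|\qquad(x_n\ne0).$$
Evaluate this at $x_*+sx$, divide by $s$ and let $s\to0$. By \eqref{order2} we obtain $-x_*\cdot\nabla H(x)\ge2\delta|x_n|$ for a quadratic form $H$. The left side is odd in $x$, so this is impossible.
\end{proof}

\section{An inequality for nearly flat charges}

By \eqref{pot}, the difference $w$ of two solutions is a harmonic function plus the potential of a charge $\sigma=\chi_K-\chi_{K'}$, and $\sigma w\le0$. Near a collision point this charge is nearly flat. We will show that these two properties alone prevent certain perturbations from decaying faster than $|x|^2$. The proof is a weighted energy estimate. For related uses of power weights and the Mellin transform, see \cite{Ei}.

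\subsection{A quadratic form on the sphere}
Let $S$ be the unit sphere, $S_\eta=S\cap\{|x_n|>\eta\}$, and let $\|\cdot\|$ be the norm of $L^2(S)$. Let $\mathcal H_1$ be the space of harmonic quadratic forms, and $\mathcal H_2$ the span of $x_i|x_n|$, $i<n$. These spaces are orthogonal on $S$, and $\Delta_S+2n$ annihilates both off the equator. Put
$$A(\varphi)=\|\nabla_S\varphi\|^2-2n\|\varphi\|^2.$$
Then $A(H,\cdot)=0$ for $H\in\mathcal H_1$, and $A(\psi)=0$ for $\psi\in\mathcal H_2$.

Consider complex triples $\mathbf v=(\varphi,H,\psi)$, where $H\in\mathcal H_1$, $\psi\in\mathcal H_2$, and $\varphi\in H^1(S)$ is $L^2$-orthogonal to both spaces. For $\xi\in\R$ define
\begin{align*}
G_\xi\mathbf v&=(\Delta_S+2n)\varphi+(n+2+i\xi)(i\xi\varphi+H+\psi),\\
\mathcal A_\xi(\mathbf v)&=A(\varphi)+\xi^2\|\varphi\|^2+\|H\|^2-\|\psi\|^2,\\
|\mathbf v|_\xi^2&=\|\varphi\|_{H^1}^2+\xi^2\|\varphi\|^2+\|H\|^2+\|\psi\|^2.
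\end{align*}

\begin{lemma}\label{pos}
If $\mathbf v\ne0$ and $G_\xi\mathbf v=0$ on $S_0$, then $\mathcal A_\xi(\mathbf v)>0$.
\end{lemma}

\begin{proof}
Everything commutes with rotations of $y$. So we may assume that the dependence on $y/|y|$ is given by one homogeneous harmonic polynomial $Y(y)$, of degree $\ell$. If $\ell\ge3$, then $H=\psi=0$ and $A(\varphi)>0$. Let $\ell\le2$.

First let $\xi\ne0$; by conjugation we may take $\xi>0$. Put $z=2+i\xi$ and $\Xi=\varphi+(H+\psi)/i\xi$. The equation says that
$$\Delta_S\Xi+z(z+n-2)\Xi=0\quad\text{on }S_0.$$
Testing with $\psi/i\xi$, which vanishes on the equator, gives $\re A(\varphi,\psi/i\xi)=-\|\psi\|^2$. Hence $\mathcal A_\xi(\mathbf v)=A(\Xi)+\xi^2\|\Xi\|^2$. Up to a constant factor,
$$\Xi=Y(y)\,{}_2F_1\big(\alpha,\beta;\alpha+\beta+\tfrac12;|y|^2\big),\qquad
\alpha=\frac{\ell-z}2,\quad\beta=\frac{\ell+z+n-2}2.$$
Put $\Gamma_*(\alpha)=\Gamma(\alpha+\frac12)/\Gamma(\alpha)$. By Gauss's connection formula, near the equator we have $\Xi=k\,Y(y)(1-\Lambda|x_n|+O(x_n^2))$, where
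$$k=\frac{\sqrt\pi\,\Gamma(\alpha+\beta+\frac12)}{\Gamma(\alpha+\frac12)\Gamma(\beta+\frac12)}\ne0,\qquad
\Lambda=2\Gamma_*(\alpha)\Gamma_*(\beta).$$
Normalize $Y$ in $L^2$ of the equator. Then Green's formula gives
$$\mathcal A_\xi(\mathbf v)=2|k|^2\re\Lambda.$$

By the reflection formula, $\Gamma_*(\alpha)=\tan(\pi\alpha)\Gamma_*(\frac12-\alpha)$. So
$$\Lambda=-2i\tau\,\Gamma_*\Big(\frac{3-\ell+i\xi}2\Big)\Gamma_*\Big(\frac{\ell+n+i\xi}2\Big),$$
where $\tau=\tanh(\pi\xi/2)$ for $\ell=0,2$, and $\tau=\coth(\pi\xi/2)$ for $\ell=1$. For $s,t>0$, Euler's product gives
$$\arg\Gamma_*(s+it)=\sum_{j\ge0}\Big(\arctan\frac t{s+j}-\arctan\frac t{s+j+\frac12}\Big).$$
This number lies in $(0,\pi/2)$, and is at least $ct$ for small $t$. Therefore $\re\Lambda>0$, which settles the case $\xi\ne0$.

These formulas also give $|k|^2\re\Lambda\ge c\xi^2$ as $\xi\to0$. Indeed, for $\ell=0,2$ we have $|k|\ge c$ and $\re\Lambda\ge c\xi^2$, while for $\ell=1$ we have $|k|\ge c\xi$ and $\re\Lambda\ge c$. Next, $\Xi$ is holomorphic in $z$. At $z=2$ it equals $(1-\frac n{n-1}|y|^2)Y$, $|x_n|Y$ or $Y$ for $\ell=0,1,2$ respectively, and so lies in $\mathcal H_1\oplus\mathcal H_2$. Hence $|\mathbf v|_\xi=O(\xi)$. Thus $\mathcal A_\xi\ge c|\cdot|^2_\xi$ on the kernel of $G_\xi$, uniformly for small $\xi\ne0$.

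Finally, the Dirichlet kernel of $\Delta_S+2n$ on $S_0$ is spanned by $x_ix_n$ and $x_i|x_n|$, $i<n$. So $G_0$ maps onto $H^{-1}(S_0)$, by the Fredholm alternative. Hence every element of $\ker G_0$ is a limit of elements of $\ker G_\xi$, and the uniform bound extends to $\xi=0$.
\end{proof}

\begin{lemma}\label{coer}
There are $\eta_2,c,C>0$ such that for all $\xi$ and $\mathbf v$,
$$c|\mathbf v|_\xi^2\le\mathcal A_\xi(\mathbf v)+C(1+\xi^2)^{-1}\|G_\xi\mathbf v\|^2_{H^{-1}(S_{\eta_2})}.$$
\end{lemma}

\begin{proof}
Otherwise there are $\xi_j,\mathbf v_j$ with $|\mathbf v_j|_{\xi_j}=1$ and $\limsup\mathcal A_{\xi_j}(\mathbf v_j)\le0$, such that $G_{\xi_j}\mathbf v_j/(1+|\xi_j|)\to0$ in distributions on $S_0$. Note that
$$\mathcal A_{\xi_j}(\mathbf v_j)=1-(2n+1)\|\varphi_j\|^2-2\|\psi_j\|^2.$$
If $\xi_j$ is bounded, it follows that a weak limit of $\mathbf v_j$ is nonzero, and this limit contradicts Lemma \ref{pos}. If $|\xi_j|\to\infty$, then $\varphi_j\to0$ in $L^2$, and $i\xi_j\varphi_j+H_j+\psi_j\to0$ weakly. By orthogonality $\psi_j\to0$. So $\mathcal A_{\xi_j}(\mathbf v_j)\to1$, again a contradiction.
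\end{proof}

\subsection{The inequality}
Let $\mathcal P$ be the $2n$-dimensional space spanned by the affine functions and by $x_ix_n$, $i<n$, with any fixed norm. Put
$$\lambda(x)=\frac1{1+|x|^{n+2}},\qquad [g]^2=\int_{\R^n}g^2\left(|x|^{-n-1}+|x|^2\right)dx.$$

\begin{theorem}\label{flat}
There are $\eps,C>0$, depending only on $n$, with the following property. Let $0<r<\eps$ and $P\in\mathcal P$. Let $\sigma,g$ be bounded, with $[g]<\infty$. Assume that $\sigma$ has compact support and vanishes on $\{|x|\ge r/3,\ |x_n|>\eps|x|^{3/2}\}$. If
$$w=\lambda P+N(\sigma+g)\quad\text{and}\quad\sigma w\le0,$$
then
$$|P|\le C(\beta+[g]),\quad\text{where}\quad
\beta^2=r^{-n-2}\int_{D_r\setminus D_{r/3}}\left(|\nabla w|^2+r^{-2}w^2\right)dx.$$
\end{theorem}

\begin{proof}
\emph{Step 1: passing to the cylinder.} Put $f=N(\sigma+g)$, $E=\int|\nabla f|^2dx$ and $\kappa=\beta+[g]+r^{1/2}|P|$. Write $P=P_1+P_2$ with $P_1$ affine and $P_2$ quadratic, and regard $P_2$ as an element of $\mathcal H_1$.

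We work on $\mathcal C=\R\times S$, with $s=\log|x|$ and the measure $|x|^{-n}dx$. There $\Delta(|x|^2v)=Lv$, where
$$L=\partial_s^2+(n+2)\partial_s+\Delta_S+2n.$$
Let $\zeta(s)$ be a standard cutoff, equal to $0$ for $|x|\le r/3$ and to $1$ for $|x|\ge r$. Define
$$v=\zeta|x|^{-2}(f+P)-P_2.$$
Then $v=-P_2$ near $s=-\infty$, and $v=|x|^{-2}(f+P_1)$ for $|x|\ge r$. On the transition annulus, the function $|x|^{-2}(f+P)=|x|^{-2}(w+(1-\lambda)P)$ has $H^1$ norm at most $C\kappa$. So
$$Lv=-\zeta\sigma+h,$$
where $h+\zeta g$ is supported in that annulus and has $L^2$ norm at most $C\kappa$.

For each $s$, decompose $v=\varphi+H+\psi$ orthogonally, with $H\in\mathcal H_1$ and $\psi\in\mathcal H_2$. Put
$$\mathcal N^2=E+|P|^2+\int\left(\|v_s\|^2+\|\varphi\|_{H^1}^2\right)ds,\qquad
M(s)^2=\|v\|_{H^1}^2+\|v_s\|^2.$$
Then $\mathcal N<\infty$, and
\begin{equation}\label{hardy}
\int(e^{s/4}+e^s)M^2ds\le C\mathcal N^2,\qquad
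\int\|h\|(M+|P|)\,ds\le C\kappa(\mathcal N+\kappa).
\end{equation}
The first bound follows from Hardy's inequality for $f$ when $s>0$, and by integrating $v_s$ when $s<0$. The second follows from the first, from $[g]^2=\int(e^{-s}+e^{(n+2)s})\|g\|^2ds$, and from the bound on the transition annulus.

\emph{Step 2: coercivity.} Integration by parts gives
\begin{multline*}
I:=-\int_{\mathcal C}Lv\,(v-2\psi)\\
=\int\left(A(\varphi)+\|\varphi_s\|^2+\|H_s\|^2-\|\psi_s\|^2\right)ds+\frac{n+2}2\|P_2\|^2.
\end{multline*}
Off the equator, the Fourier transform of $Lv$ in $s$ is $G_\xi(\widehat\varphi,\widehat{H_s},\widehat{\psi_s})$. We apply Lemma \ref{coer} and Plancherel's theorem. Since also $|P_1|^2\le CE+C\int_0^1\|v_s\|^2ds$, we obtain
$$c\mathcal N^2\le E+I+C\|Lv\|^2_{H^{-1}(\R\times S_{\eta_2})}.$$
On $\R\times S_{\eta_2}$ we have $Lv=h$ as long as $\eps e^{s/2}\le\eta_2$. For larger $s$ we bound $Lv$ in $H^{-1}$ by the $H^1$ norm of $v$, and use \eqref{hardy}. So the last norm is at most $C(\kappa+\eps\mathcal N)$.

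\emph{Step 3: flatness.} Put $\Psi=P_2+2\psi$. Then
$$I=\int_{\R^n}\sigma\zeta^2(f+P)|x|^{-n-2}dx-\int_{\mathcal C}\zeta\sigma\Psi-\int_{\mathcal C}h(v-2\psi).$$
The last term is controlled by \eqref{hardy}. In the middle term insert a cutoff $\chi(x_n/\eps|x|^{3/2})$ equal to $1$ on the support of $\zeta\sigma$, and substitute $\zeta\sigma=h-Lv$. Since $\Psi$ vanishes on the equator, the function $\chi\Psi$ and its gradient on $\mathcal C$ are bounded by $C(M+|P|)$. For each $s$ they are supported in a set of measure $C\eps e^{s/2}$. Hence
$$\Big|\int_{\mathcal C}Lv\,\chi\Psi\Big|\le C\eps^{1/2}\int e^{s/4}M(M+|P|)\,ds\le C\eps^{1/2}\mathcal N^2.$$
Also $E\le\int\sigma f\,dx+C[g]E^{1/2}$, by Hardy's inequality. For small $\eps$ we conclude that
\begin{equation}\label{almost}
c\mathcal N^2\le\int_{\R^n}\sigma\left(f+\zeta^2|x|^{-n-2}(f+P)\right)dx+C\kappa(\mathcal N+\kappa).
\end{equation}

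\emph{Step 4: the sign condition.} The function $\lambda$ was chosen so that
$$f+\zeta^2|x|^{-n-2}(f+P)=\left(1+\zeta^2|x|^{-n-2}\right)w-(1-\zeta^2)\lambda P.$$
The first term on the right contributes a nonpositive amount to \eqref{almost}. The gradient of the second has $L^2$ norm at most $Cr^{1/2}|P|$. As $\sigma=-\Delta f-g$, this term contributes at most $C\kappa(\mathcal N+\kappa)$. Thus $|P|\le\mathcal N\le C\kappa$, and the term $r^{1/2}|P|$ in $\kappa$ is absorbed if $\eps$ is small.
\end{proof}

\section{Perturbations of the gravity potential}

Let $(0,t_0)$ be a singular point for $B$, and $K=K(t_0)$. Fix $r_0,M>0$. We treat the two kinds of points together, with the following notation:
$$
\begin{array}{llll}
\text{collapse:}& d=n+1,&\gamma=5/4,&\omega(s)=\eta s;\\
\text{collision:}& d=2n,&\gamma=2,&\omega(s)=Ms^{3/2}.
\end{array}
$$
Here $\eta=\eta(n)\le\eta_1$ is a small constant, chosen in the next proof.

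\begin{theorem}\label{trans}
There are open sets $K\subset U'\Subset U\Subset B$, a $d$-dimensional space $F$ of harmonic polynomials, and $C,r_1>0$ with the following property. Let $\theta\in F$, let $k$ be harmonic in $U$, and let $\sigma$ be bounded and supported in $U'$. Let $w=\theta+k+N\sigma$ and $0<r<r_1$. If $\sigma w\le0$ and
\begin{equation}\label{thin}
\dist(x,V)\le\omega(\max(|x|,r))\quad\text{on }\supp\sigma\cap D_{r_0},
\end{equation}
then $|\theta|\le C\left(r^{-\gamma}\|w\|_r+\sup_U|k|\right)$.
\end{theorem}

\begin{proof}
We first use potentials of sources placed in the liquid instead of polynomials. We will find sources $g_P$, depending linearly on a parameter $P$ in a $d$-dimensional space, and supported in a compact subset of the unbounded component of $\R^n\setminus\overline U$. They will have the property that, under the same hypotheses, $w=Ng_P+k+N\sigma$ satisfies
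\begin{equation}\label{source}
|P|\le C_1\big(r^{-\gamma}\|w\|_r+\sup_U|k|\big).
\end{equation}
This suffices. By Runge's theorem for harmonic functions \cite{AG}, there are harmonic polynomials $\theta_P$, linear in $P$, with $\sup_U|\theta_P-Ng_P|\le|P|/2C_1$. The difference can be included in $k$. The resulting estimate with $\sigma=k=0$ shows that $P\mapsto\theta_P$ is injective, and we take its image for $F$.

In both cases we will dilate the picture by a large fixed factor, which affects only the constants. We also multiply $k$ by a cutoff $\chi$, supported in $U$ and equal to $1$ on $U'$, so that $w$ is defined on $\R^n$.

\emph{Collision.} Let $V=\{x_n=0\}$. For $P\in\mathcal P$, let $g_P$ be the restriction of $-\Delta(\lambda P)$ to $\{|x_n|\ge\delta,\ |x|\le1/\delta\}$. We have
$$|\Delta(\lambda P)|\le C|P|\min(|x|^n,|x|^{-n-2}).$$
So $Ng_P=\lambda P+Ng'$, where $[g']/|P|\to0$ as $\delta\to0$. Fix $\delta$ so that $C[g']\le|P|/2$, with the constant $C$ of Theorem \ref{flat}. After a large dilation, the sources are disjoint from $K$, and \eqref{thin} implies the support condition of that theorem for the radius $r/4$. Since the complement of $K$ is connected, we can choose $U$ and $U'$ as required.

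Apply Theorem \ref{flat} with $g=g'-\Delta(\chi k)$. The function $\Delta(\chi k)$ vanishes in $U'$, so $[\Delta(\chi k)]\le C\sup_U|k|$. In $D_r$ we have $w\Delta w\ge0$, so $\beta\le Cr^{-2}\|w\|_r$ by Caccioppoli's inequality and the subharmonicity of $|w|$. This proves \eqref{source}.

\emph{Collapse.} Let $e\perp V$ be a unit vector. For affine $P$, choose $g_P$ supported in $\{|x-e|\le1/4\}$ with $Ng_P=P+O(|x|^2)$. This is possible because the Newtonian kernel and its first derivatives are linearly independent on any ball. After a large dilation, $r_0\ge1/\eta$, $D_1\subset B$, and the sources are joined to infinity outside $K\cup\overline D_{1/2}$ by a path which starts along the ray through $e$. Choose $U'\supset K\cup\overline D_{1/2}$ and $U$ accordingly.

We may assume that $\sup_U|k|/|P|$ is as small as we wish, since otherwise \eqref{source} is trivial. Then $h=Ng_P+\chi k$ has $\|\nabla h\|_{L^2}\le C(n)|P|$. For $f=N\sigma$, the sign condition gives
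$$\int|\nabla f|^2=\int\sigma f\le-\int\sigma h=-\int\nabla f\cdot\nabla h,$$
so $\|\nabla f\|_{L^2}\le C(n)|P|$. By \eqref{thin}, any weak limit of functions $f/|P|$ with $\eta\to0$ is harmonic off $V$. It has finite energy and $V$ has zero capacity, so it vanishes. Thus $\|f\|_1/|P|$ is arbitrarily small if $\eta$ is small.

Lemma \ref{three} with $R=1/2$ gives
$$\|w\|_s\le C(n)s^{3/2}|P|+Cr^{-5/4}\|w\|_r\qquad(r\le s\le1/2).$$
On the other hand, $\|Ng_P\|_s\ge c(n)s|P|$ for small $s$. Fix $s$ with $C(n)s^{3/2}\le c(n)s/4$. Then take $\eta$ and $\sup_U|k|/|P|$ so small that $\|f\|_s+\|k\|_s\le c(n)s|P|/2$. This proves \eqref{source}.
\end{proof}

\section{Removal of degenerate points}

\begin{theorem}\label{generic}
The set $\mathcal G$ is open and dense, and each $B\in\mathcal G$ has finitely many singular points.
\end{theorem}

\begin{proof}
By (O3) and Lemma \ref{short}, singular points of bubbles $B_j\to B$ subconverge to singular points of $B$. In particular the singular set of each flow is compact. So Theorems \ref{iso1} and \ref{iso2} give the finiteness and the openness. They also show that the degenerate triples $(B,x,t)$ form a closed subset of $\mathcal B\times\R^n\times(0,\infty)$. Within it, the collisions form a closed set and the collapses an open set.

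Fix a degenerate triple $(B,0,t_0)$. Let $\mathcal W$ be the set of degenerate triples of the same kind in a small closed neighborhood of it. The projection of $\mathcal W$ to $\mathcal B$ is closed. We will show that it has empty interior. Countably many sets $\mathcal W$ cover all degenerate triples, so density then follows from Baire's theorem.

\emph{Step 1: a family of bubbles.} The \emph{frame} $\alpha$ of a collapse point is its position $x$. The frame of a collision point is $(x,\nu)$, where $\nu$ is the unit normal to $V$ close to $e_n$. In both cases the pairs $(\alpha,t)$ range over a manifold of dimension $d$. Let $R_\alpha$ be a rigid motion taking the frame of $(B,0,t_0)$ to $\alpha$, smooth in $\alpha$ and equal to the identity at that frame. For collapses we take translations.

By (O3) and (O4), there are $r_0$ and $M$ such that for all nearby triples of the same kind, the zero set of $u\circ R_\alpha$ satisfies $\dist(x,V)\le\omega(|x|)/6$ in $D_{2r_0}$. Take $F$ and $U$ from Theorem \ref{trans}.

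Each $\theta\in F$ agrees in $B$ with a single layer potential of a smooth density on $\partial B$, as one sees by extending it harmonically to the exterior. So there are smooth compactly supported vector fields $X_\theta$, linear in $\theta$, such that the first variation of $\Pi_B$ along $X_\theta$ equals $\theta$ in $B$. Let $B'$ be any bubble near $B$, and put $B_\theta=(\mathrm{id}+X_\theta)(B')$ for $\theta$ in a small closed ball of $F$. It suffices to prove that for almost every $\theta$, the bubble $B_\theta$ is not in the projection of $\mathcal W$.

Let $u,u'$ be the solutions for $(B_\theta,t)$ and $(B_{\theta'},t')$, and let $R,R'$ be rigid motions near the identity. By \eqref{pot},
$$w:=u\circ R-u'\circ R'=(\theta-\theta')+k+N\sigma,$$
where $\sigma$ is supported in $U'$, $\sigma w\le0$, and $k$ is harmonic in $U$. Moreover,
$$\sup_U|k|\le\delta|\theta-\theta'|+C(|R-R'|+|t-t'|),$$
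where $\delta$ is as small as we wish if all the neighborhoods are small. So whenever \eqref{thin} holds and $r<r_1$,
\begin{equation}\label{key}
|\theta-\theta'|\le C\left(r^{-\gamma}\|w\|_r+|R-R'|+|t-t'|\right).
\end{equation}

\emph{Step 2: a Lipschitz map.} Let $Z$ be the compact set of pairs $(\alpha,t)$ which come from triples $(B_\theta,x,t)\in\mathcal W$. For two such pairs take $R=R_\alpha$ and $R'=R_{\alpha'}$. Then \eqref{thin} holds for all $r$. Also $w=O(|x|^2)$ for collapses, and $w=O(|x|^3)$ for collisions. Letting $r\to0$ in \eqref{key}, we see that $\theta$ is a Lipschitz function $\Theta(\alpha,t)$ on $Z$. Extend it to a Lipschitz map on a neighborhood of $Z$.

We must show that $\Theta(Z)$ has measure zero. The source and the target both have dimension $d$. So by the area formula it suffices to show that $d\Theta$ has a nonzero kernel at almost every point of $Z$.

\emph{Step 3: collapses.} Let $(x,t)$ be a density point of $Z$ at which $\Theta$ is differentiable, and let $e$ be a degenerate direction there. For small $\eps$ there are points $(x',t')=(x+\eps e,t)+o(\eps)$ in $Z$. Let $u,u'$ be the corresponding solutions. By Step 2, $u(x+\cdot)-u'(x'+\cdot)=O(\eps)$ in $D_{r_0}$. So \eqref{uniform} gives
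$$\|u(x+\cdot)-u'(x'+\cdot)\|_r\le C\eps r^{3/2}.$$
Since $u'\to u$ in $C^1$, we also have $u'(x'+\cdot)-u'(x+\cdot)=\eps\,\partial_eu(x+\cdot)+o(\eps)$. Thus $w=(u-u')(x+\cdot)$ satisfies $\|w\|_r\le C\eps r^{3/2}+o(\eps)$. For fixed $r$ and small $\eps$, condition \eqref{thin} holds with $R=R'=R_x$. So \eqref{key} gives $|d\Theta(e,0)|\le Cr^{1/4}$. As $r$ is arbitrary, $d\Theta(e,0)=0$.

\emph{Step 4: collisions.} By Egorov's theorem, $Z$ is exhausted up to a null set by compact sets $Z'$ on which the expansion $u\circ R_\alpha=\frac12x_n^2+q+o(|x|^3)$ is uniform. On such a set $q$ is continuous. Let $(\alpha,t)$ be a density point of $Z'$ at which $\Theta$ is differentiable. Let $a,b$ be its forms, and let $e$ be a unit vector in the kernel of $b$.

Let $J_\eps$ be a smooth family of rigid motions with $J_0=\mathrm{id}$, taking the origin to $(\eps e,a(\eps e))$ and $e_n$ to the normal of the graph of $a$ at that point. For $|x|\le3\eps$,
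$$J_\eps x=\big(y+\eps e+O(\eps^2),\ x_n+a(y+\eps e)-a(y)+O(\eps^3)\big).$$
Since $b(y+\eps e)=b(y)$, substitution in \eqref{cubic} gives
\begin{equation}\label{slide}
u\circ R_\alpha\circ J_\eps=\tfrac12x_n^2+q+o(\eps^3)\quad\text{in }D_{3\eps}.
\end{equation}
Let $\alpha_\eps$ be the image of the frame $(0,e_n)$ under $R_\alpha J_\eps$. This is a smooth curve with nonzero velocity $\dot\alpha$ at $\eps=0$. Choose $(\alpha',t')\in Z'$ at distance $o(\eps)$ from $(\alpha_\eps,t)$, with solution $u'$. Choose $R'=R_\alpha+o(\eps)$ so that $R'J_\eps$ takes $(0,e_n)$ to $\alpha'$.

The motions $R'J_\eps$ and $R_{\alpha'}$ differ by a rotation about $e_n$ which tends to the identity. So by the choice of $Z'$, formula \eqref{slide} also holds for $u'\circ R'\circ J_\eps$. Hence $w=u\circ R_\alpha-u'\circ R'$ is $o(\eps^3)$ in $D_\eps$. The motion $J_\eps$ changes $x_n$ by $O(\eps\max(|x|,\eps))$, so \eqref{thin} holds with $r=\eps$. Now \eqref{key} gives $|\theta-\theta'|=o(\eps)$. Thus $d\Theta(\dot\alpha,0)=0$, which completes the proof.
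\end{proof}

\begin{remark}
Step 4 needs the exact exponent $2$ in Theorem \ref{flat}. Any loss in the exponent would require a rate of convergence in (O4).
\end{remark}

\section{Topological transformations of a generic bubble}

\subsection{Convex sections}
The following lemma is an instance of a standard barrier argument of Caffarelli \cite{C}.

\begin{lemma}\label{convex}
Let $(0,t_0)$ be a singular point. For $(x,t)$ near $(0,t_0)$, the function $u_t$ is convex in the directions orthogonal to $V$.
\end{lemma}

\begin{proof}
Rescale so that $u=u_t$ is very close to $p$ in $D_4$. Let $v$ be a second difference quotient of $u$, with a small step, in a direction orthogonal to $V$. Then $v\ge0$ on $\{u=0\}$, $v$ is superharmonic on $\{u>0\}$, and $v\ge c>0$ outside a thin neighborhood of $V$. So $v_-$ is a bounded subharmonic function with thin support, and it is small in $D_2$.

Suppose that $v(x^0)<0$ for some $x^0\in D_1$. For a small fixed $c'>0$, the function $v+c'(|x-x^0|^2/2n-u)$ is superharmonic in $\{u>0,\ |x-x^0|<1\}$. It is nonnegative on the boundary of this set and negative at $x^0$, which is impossible.
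\end{proof}

\subsection{Proof of Theorem \ref{main}}
In view of Theorem \ref{generic}, it remains to describe the flow of a bubble $B\in\mathcal G$.

(i) Between singular times, $\partial K(t)$ is smooth and varies continuously in $C^\infty$ by (O2), so it moves by isotopy. Let $x$ be a maximum point of $T$ on a component of $K(t)$. If $x$ were regular at the time $T(x)$, the adjacent interior points of $K(T(x))$ would have larger $T$. So $(x,T(x))$ is singular, and this bounds the number of components.

(ii) A component of $K(t_0)$ which disappears at the time $t_0$ consists of singular points. By (i), it is a single isolated point of $K(t_0)$. Then $u_{t_0}$ is smooth near it, and nondegeneracy forces $m=0$. Conversely, a singular point with $m=0$ is isolated in $K(t_0)$ by (O3), so a component disappears there. It is convex for $t$ near $t_0$ by Lemma \ref{convex}.

(iii) Let $x_0=0$, and write $x=(x',s)$, where $V$ is the $s$-axis. For small fixed $r$ put $\tau(s)=\max_{|x'|\le r}T(x',s)$. The section of $K(t)$ at height $s$ is convex by Lemma \ref{convex}, and it is nonempty exactly when $t\le\tau(s)$. The function $\tau$ is continuous and $\tau(0)=t_0$. For small $s$ the maximum is not attained at $|x'|=r$.

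Let $s\ne0$ be small. The section of $K(\tau(s))$ at height $s$ contains no interior points of $K(\tau(s))$, so it consists of regular points. Near each of them, $K(\tau(s))$ is tangent to the plane of the section and lies on one side of it. The side is the same for all these points, because the section is connected. So $\tau>\tau(s)$ on one side of $s$, and $\tau<\tau(s)$ on the other. Thus $\tau$ has no local extrema for small $s\neq0$, and it is strictly monotone on each side of $0$.

We claim that it increases with $|s|$. The alternative $u_{t_0}-p=O(|x|^3)$ in (O5) is excluded, since by Caccioppoli's inequality it would make the direction of $V$ degenerate. If $\tau<t_0$ on one side, then $u_{t_0}-p$ is harmonic on that side and nonnegative on $V$. The limit in (O5) is then nonnegative on half of $V$, a contradiction. This proves (iii).

(iv) The two sheets are given by Lemma \ref{sheets}. For $t>t_0$ the liquid contains a neighborhood of $x_0$, so it joins the two sides. Take a small closed ball about $x_0$ which contains no other point that is ever singular. For $t$ near $t_0$, the set $K(t)$ meets its boundary sphere in a connected band. For $t\le t_0$, the part of $K(t)$ in the ball is the region between two sheets. For $t>t_0$, a component not joined to the band would be a component of $K(t)$. By the proof of (i) it would contain a later singular point, and there is none. The theorem is proved. \qed

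\end{document}
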